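\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}

\title[Analytic content and Serrin domains of arbitrary connectivity]{Khavinson's problem on analytic content and Serrin domains of arbitrary connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30E10, 35N25, 35R35}
\keywords{Analytic content, Serrin's overdetermined problem, quadrature identity, central configuration}

\begin{document}

\begin{abstract}
We study the planar domains whose analytic content attains the isoperimetric lower bound,
$$
\inf_{\varphi\in R(\overline\Omega)}\|\bar z-\varphi\|_{C(\overline\Omega)}=\frac{2|\Omega|}{P(\Omega)}.
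$$
Khavinson conjectured that disks and annuli are the only such domains, and a published theorem asserts that they have at most one hole.

We prove that extremal domains exist in every connectivity, finite or infinite. The same holds in every dimension $n\ge2$ for approximation by harmonic vector fields. In particular, for every $m$ there are bounded analytic domains with $m$ holes on which $-\Delta u=n$ has a solution that is locally constant on the boundary and has normal derivative one on the whole boundary.

We also show that every central configuration which is nondegenerate in its symmetry class gives rise to extremal domains, and to domains whose torsion function has locally constant normal derivative.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{analytic content} of a compact set $K\subset\mathbb C$ is
$$
\lambda(K):=\inf_{\varphi\in R(K)}\|\bar z-\varphi\|_{C(K)},
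$$
where $R(K)$ is the uniform closure of the rational functions with poles off $K$. Theorems of Alexander \cite{A1973} and Khavinson \cite{K1984} bound it in terms of area and perimeter:
\begin{equation}\label{eq:sandwich}
\frac{2|K|}{P(K)}\le\lambda(K)\le\sqrt{\frac{|K|}{\pi}}.
\end{equation}
These two bounds contain the isoperimetric inequality. Up to negligible sets, only disks attain the upper one; see \cite{GK1989} and the survey \cite{BK2006}.

Khavinson \cite{K1987} asked which sets attain the lower bound. He proved that the disk is the only simply connected example with analytic boundary, and he conjectured that disks and annuli are the only finitely connected ones. A proof of the conjecture was published in \cite{ABKT2019}. It has two parts: an extremal domain has at most one hole, and an extremal domain with one hole is an annulus.

The second part conflicts with a later construction of Kamburov and Sciaraffia \cite{KS2021}, as we explain below. That construction does not bear on the first part, and it leaves the question of which connectivities can occur. In this paper we show that all of them do.

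\subsection{From analytic content to Serrin's problem}

A vector field $f$ on an open subset of $\R^n$ is \emph{harmonic} if it is smooth, $\operatorname{div}f=0$, and $Df$ is symmetric. Following Gustafsson and Khavinson \cite{GK1994}, for compact $K\subset\R^n$ we set
$$
\lambda(K):=\inf\Big\{\sup_{x\in K}|x-f(x)|:\ f\text{ is a harmonic vector field near }K\Big\}.
$$
When $n=2$, harmonic vector fields are the conjugates of holomorphic functions, so this is the analytic content by Runge's theorem. The lower bound in \eqref{eq:sandwich} becomes $\lambda(\overline\Omega)\ge n|\Omega|/P(\Omega)$, where $P(\Omega)=\mathcal H^{n-1}(\partial\Omega)$. We call $\Omega$ \emph{extremal} if equality holds. Balls and spherical shells are extremal.

Suppose that $\Omega$ is smooth, with outer boundary $\Sigma_0$ and inner boundaries $\Sigma_1,\dots,\Sigma_m$. Let $\nu$ be its inward unit normal. Serrin's problem with locally constant data asks for $u$ and constants $a_j,c_j$ such that
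\begin{equation}\label{eq:serrin}
-\Delta u=n\quad\text{in }\Omega,\qquad
u=a_j,\quad\partial_\nu u=c_j\quad\text{on }\Sigma_j,\quad 0\le j\le m.
\end{equation}
If \eqref{eq:serrin} is solvable with all $c_j=1$, then $\Omega$ is extremal and $\lambda(\overline\Omega)=1$; see Lemma~\ref{lem:extremal}. In the plane the converse holds too, and extremality is also equivalent to the quadrature identity
\begin{equation}\label{eq:quadrature}
\frac1{|\Omega|}\int_\Omega\varphi\,dA=\frac1{P(\Omega)}\int_{\partial\Omega}\varphi\,ds
\end{equation}
for bounded holomorphic $\varphi$; see \cite{K1987,GK1994}.

Serrin \cite{S1971} proved that $\Omega$ is a ball if neither $a_j$ nor $c_j$ depends on $j$. Reichel \cite{R1995} and Sirakov \cite{S2001} obtained radial symmetry when $a_j>a_0$ and $c_j\le0$ for $j\ge1$. For $m=1$, non-radial solutions bifurcate from shells. This was shown by Kamburov and Sciaraffia \cite{KS2021} with $c_0=c_1$, and in the plane by Agostiniani, Borghini and Mazzieri \cite{ABM2025} with $a_0=a_1$. Cerezo, Fern\'andez and Mira \cite{CFM2026} have since found global families of planar ring solutions.

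By Lemma~\ref{lem:extremal}, the domains of \cite{KS2021} are extremal. They therefore already disprove Khavinson's conjecture for one hole, although we have not seen this recorded. To our knowledge, no bounded Euclidean domain with $m\ge2$ was known to solve \eqref{eq:serrin}, for any choice of the constants.

\subsection{Main results}

We write $\sigma:=\mathcal H^{n-1}(\Sph^{n-1})$. An \emph{analytic ball} is a domain with real-analytic boundary whose closure is diffeomorphic to a closed ball.

\begin{thm}\label{thm:main}
For every $n\ge2$ there is $\eps_0>0$ with the following property. Let $m\in\{1,2,\dots\}\cup\{\infty\}$, and let $\rho_1,\rho_2,\dots$ be a sequence of $m$ positive numbers with
\begin{equation}\label{eq:lacunary}
\rho_1\le\eps_0,\qquad\rho_{j+1}\le\eps_0\rho_j.
\end{equation}
If $m=\infty$, assume also that $\rho_{j+1}/\rho_j\to0$. Then there are a bounded domain $\Omega\subset\R^n$, an analytic ball $D$, and $m$ analytic balls $\omega_j$ with disjoint closures in $D$, such that $\overline\Omega=\overline D\setminus\bigcup_j\omega_j$,
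$$
\lambda(\overline\Omega)=\frac{n|\Omega|}{P(\Omega)}=1,
$$
and
\begin{equation}\label{eq:size}
P(\omega_j)+n|\omega_j|=\sigma\rho_j^{n-1}\qquad\text{for every }j.
\end{equation}
If $m<\infty$, then \eqref{eq:serrin} has a solution in $\Omega$ with $c_0=\dots=c_m=1$.
\end{thm}

Since $\lambda$ scales like a length, \eqref{eq:size} shows that different sequences give non-similar domains. Thus the extremal domains with $m$ holes carry at least $m$ free parameters. For $n=2$ and finite $m$, they all satisfy \eqref{eq:quadrature}.

\begin{rem}
For $n=2$ and $2\le m<\infty$, Theorem~\ref{thm:main} contradicts the bound on connectivity in \cite{ABKT2019}. In Section~3 of the arXiv version of that paper, the bound is deduced from the assertion that the critical graph of $\varphi'(z)\,dz^2$ is connected and contains $\partial\Omega$. Here $\varphi$ is the best approximation to $\bar z$. This overlooks the possibility that the critical trajectories join interior zeros of $\varphi'$ and never reach the boundary. Our proofs do not use this diagnosis.
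\end{rem}

The holes in Theorem~\ref{thm:main} are collinear and have very different sizes. Holes of comparable size can be arranged in other patterns. Let
$$
\Gamma(x):=\log|x|\quad(n=2),\qquad\Gamma(x):=-\frac{|x|^{2-n}}{n-2}\quad(n\ge3),
$$
so that $\nabla\Gamma(x)=x/|x|^n$. Given weights $\mu_1,\dots,\mu_m>0$, a \emph{central configuration} is a critical point $\xi^0$, made of $m$ distinct points, of
$$
W(\xi):=\frac12\sum_j\mu_j|\xi_j|^2-\sum_{i<j}\mu_i\mu_j\Gamma(\xi_i-\xi_j).
$$
For $n=3$ these are the central configurations of celestial mechanics. For $n=2$ they are the relative equilibria of positive point vortices.

Let $G$ be the group of those $R\in O(n)$ for which there is a permutation $\pi_R$ with $R\xi^0_j=\xi^0_{\pi_R(j)}$ and $\mu_{\pi_R(j)}=\mu_j$. Put
$$
\mathcal L:=\{\xi\in(\R^n)^m:\ R\xi_j=\xi_{\pi_R(j)}\text{ for all }R\in G\text{ and all }j\}.
$$
We say that $\xi^0$ is \emph{nondegenerate in its symmetry class} if it is a nondegenerate critical point of $W|_{\mathcal L}$.

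Such configurations exist for all weights. Indeed, on the collinear configurations with a given ordering, $W$ is proper and has positive definite Hessian. Its minimum point is the configuration of Moulton \cite{M1910}. Regular polygons in $\R^2$ and Platonic solids in $\R^3$, with equal weights and the right radius, are further examples. For these, $\mathcal L$ is a line and $W$ has positive second derivative along it.

\begin{thm}\label{thm:central}
Let $n,m\ge2$, and let $\xi^0$ be a central configuration which is nondegenerate in its symmetry class. For every small $\delta>0$ there is a $G$-invariant extremal domain with analytic boundary and exactly $m$ holes, in which \eqref{eq:serrin} is solvable with all $c_j=1$. As $\delta\to0$, the outer boundary tends to the unit sphere, and the $j$-th hole is asymptotic to a ball with center $\delta(\xi_j^0+o(1))$ and radius $(\delta^n\mu_j)^{1/(n-1)}$.
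\end{thm}

We may instead require the Dirichlet constants to agree. This is the problem studied for one hole in \cite{ABM2025}.

\begin{thm}\label{thm:torsion}
Let $\xi^0$ be as in Theorem~\ref{thm:central}. For every small $\delta>0$ there is a bounded $G$-invariant domain $\Omega$ with analytic boundary and exactly $m$ holes, located at $\delta(\xi^0_j+o(1))$, such that the solution of
$$
-\Delta u=n\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega
$$
has constant normal derivative on each component of $\partial\Omega$.
\end{thm}

The proofs resemble in outline the scheme of Zhang \cite{Z2026}. That paper shows that a Jordan domain of Smirnov type satisfying the harmonic form of \eqref{eq:quadrature} is a disk, and it constructs non-Smirnov counterexamples in three moves. First, a small positive singular measure is inserted into the disk solution, following Duren, Shapiro and Shields \cite{DSS1966}. Second, a smooth correction is found by contraction, since the linearized operator is invertible off the first Fourier modes. Third, the first modes are removed by symmetry or by redistributing the singular mass.

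The singular measure of \cite{Z2026} lives on the boundary and makes $\nabla u$ unbounded, whereas an extremal domain has $|\nabla u|\le1$. Our singular measure lies in the interior and is atomic. Near an atom of mass $\sigma\rho^{n-1}$, the gradient has length about one on the sphere of radius $\rho$, so each atom can be enclosed in a hole. The multiplier $(k-1)/(k+1)$ of \cite{Z2026} reappears as $k-1$ on every boundary component. The first modes become forces on the atoms, and we cancel them by moving the atoms. Our estimates do not depend on the number of atoms, which is what allows $m=\infty$.

\begin{rem}
Replacing point vortices by holes is a familiar device in fluid mechanics. See \cite{T2015,CWW2023} for hollow vortices in irrotational flow, and \cite{BCGHM2026} for rotating vortex patches with several holes. Finite-dimensional reductions for overdetermined problems appear in \cite{PS2009}, and domains in spheres with many boundary components are constructed for a different overdetermined problem in \cite{HKM2025}. We do not attempt to classify extremal domains.
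\end{rem}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains two integral identities and the linear theory on perturbed balls. In Section~\ref{sec:correction} we construct the smooth correction and reduce \eqref{eq:serrin} to a balancing condition. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:central} and~\ref{thm:torsion} in Section~\ref{sec:central}.

\section{Preliminaries}\label{sec:prelim}

We write $\Sph:=\Sph^{n-1}$ and fix $\alpha:=1/2$. All $C^k$ norms are chosen $O(n)$-invariant. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $n$.

We use the following case of the regularity theorem of Kinderlehrer and Nirenberg \cite{KN1977}. Suppose that $-\Delta u=n$ on one side of a $C^{2,\alpha}$ hypersurface $\Sigma$, that $u$ is $C^{2,\alpha}$ up to $\Sigma$, and that $u$ and $\partial_\nu u\ne0$ are constant on $\Sigma$. Then $\Sigma$ is real analytic. By analytic boundary regularity, $u$ then continues across $\Sigma$ as a solution.

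\subsection{Two integral identities}

The first lemma is a quantitative form of an observation from \cite{K1987,GK1994}.

\begin{lem}\label{lem:extremal}
Let $\Omega$ be a bounded domain of class $C^{2,\alpha}$.
\begin{enumerate}[(i)]
\item If $f$ is a harmonic vector field near $\overline\Omega$, then $n|\Omega|\le P(\Omega)\sup_{\partial\Omega}|x-f|$.
\item If $-\Delta v=n$ near $\overline\Omega$ and $|\nabla v-\nu|\le e$ on $\partial\Omega$, then
$$
\lambda(\overline\Omega)\le1+e,\qquad\big|n|\Omega|-P(\Omega)\big|\le eP(\Omega).
$$
\end{enumerate}
In particular, if $u\in C^{2,\alpha}(\overline\Omega)$ solves \eqref{eq:serrin} with all $c_j=1$, then $\lambda(\overline\Omega)=n|\Omega|/P(\Omega)=1$.
\end{lem}

\begin{proof}
Part (i) is the divergence theorem for $x-f$. In (ii), the field $f:=x+\nabla v$ is harmonic. The components of $\nabla v$ are harmonic functions, so $|x-f|=|\nabla v|\le1+e$ in $\overline\Omega$ by the maximum principle. Moreover, $n|\Omega|=\int_{\partial\Omega}\partial_\nu v$. For the last assertion, $u$ continues across $\partial\Omega$ and $\nabla u=\nu$ there, so (ii) applies with $e=0$.
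\end{proof}

\begin{lem}\label{lem:force}
Let $\Omega$ be a bounded $C^2$ domain. Suppose that $u\in C^2(\overline\Omega)$ is locally constant on $\partial\Omega$ and $-\Delta u=n$. Then
$$
\int_{\partial\Omega}(\partial_\nu u)^2\,\nu\,d\mathcal H^{n-1}=0.
$$
\end{lem}

\begin{proof}
The tensor $T:=\nabla u\otimes\nabla u-(\frac12|\nabla u|^2-nu)I$ is divergence free. On the boundary, $T\nu=(\frac12(\partial_\nu u)^2+nu)\nu$. Since $\nu$ has integral zero over each boundary component, the claim follows.
\end{proof}

\subsection{Harmonic functions on perturbed balls}

For small $\phi\in C^{2,\alpha}(\Sph)$, set
$$
X_\phi(\theta):=(1+\phi(\theta))\theta,\qquad
D_\phi:=\{r\theta:0\le r<1+\phi(\theta)\},\qquad
E_\phi:=\R^n\setminus\overline{D_\phi}.
$$
We measure a function on $\{|y|\ge3\}$ by
$$
\|z\|_*:=\max_{0\le k\le6}\ \sup_{|y|\ge3}|y|^{n-1+k}|\nabla^kz(y)|.
$$

\begin{lem}\label{lem:dirichlet}
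Let $\phi,\psi\in C^{2,\alpha}(\Sph)$, with $\phi$ small. There are unique harmonic functions $w=I_\phi\psi$ in $D_\phi$ and $z=J_\phi\psi$ in $E_\phi$, of class $C^{2,\alpha}$ up to the boundary, such that
$$
w(0)=0,\qquad z(y)=O(|y|^{1-n})\ \text{ at infinity},
$$
and both $w\circ X_\phi-\psi$ and $z\circ X_\phi-\psi$ are constant. They are linear in $\psi$ and bounded by $C\|\psi\|_{C^{2,\alpha}}$. The following depend smoothly on $(\phi,\psi)$: the traces $\nabla w\circ X_\phi$ and $\nabla z\circ X_\phi$ in $C^{1,\alpha}(\Sph)$, the function $w$ in $C^6(\overline B_{1/4})$, and the function $z$ in the norm $\|\cdot\|_*$.
\end{lem}

\begin{proof}
Choose a smooth $\chi$ with $\chi=0$ on $[0,2/3]$ and $\chi(1)=1$. The map $x\mapsto(1+\chi(|x|)\phi(x/|x|))x$ is a $C^{2,\alpha}$ diffeomorphism of $\overline B_1$ onto $\overline{D_\phi}$, and it is the identity on $B_{2/3}$. The pulled-back Laplacian and the boundary trace define a bounded operator
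$$
C^{2,\alpha}(\overline B_1)\to C^\alpha(\overline B_1)\times C^{2,\alpha}(\Sph)
$$
which depends smoothly on $\phi$. It is invertible at $\phi=0$ by Schauder theory \cite[Chapter~6]{GT2001}, so its inverse is smooth near $\phi=0$. Subtracting the value at the origin and using interior estimates gives all the claims for $w$.

For $z$, write $z(y)=|y|^{2-n}z^*(y/|y|^2)$. We need $z^*$ to be harmonic in $D_{\phi^*}$, where $1+\phi^*=(1+\phi)^{-1}$, with
$$
z^*(0)=0,\qquad z^*\circ X_{\phi^*}=(1+\phi)^{n-2}(\psi+\kappa)
$$
for some constant $\kappa$. The harmonic function with boundary values $(1+\phi)^{n-2}$ is positive at the origin. Hence $\kappa$ is uniquely determined and depends smoothly on $(\phi,\psi)$. The claims for $z$ now follow from those for the interior problem, the condition $z^*(0)=0$, and interior estimates.
\end{proof}

Let $\Lambda\psi:=\partial_rI_0\psi|_{\Sph}$. This operator multiplies spherical harmonics of degree $k$ by $k$. Writing $\bar\psi$ for the mean of $\psi$, we have
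\begin{equation}\label{eq:exterior-DN}
\partial_rJ_0\psi|_{\Sph}=-(\Lambda+n-2)(\psi-\bar\psi).
\end{equation}
By Schauder theory for the Robin problem, $\Lambda+1$ is an isomorphism from $C^{2,\alpha}(\Sph)$ onto $C^{1,\alpha}(\Sph)$. Thus $\Lambda-1$ is Fredholm of index zero. Its kernel consists of the linear functions, and its range is orthogonal to them. Consequently, $\Lambda-1$ maps
$$
\mathcal X:=\Big\{\phi\in C^{2,\alpha}(\Sph):\int_{\Sph}\phi(\theta)\,\theta\,d\mathcal H^{n-1}=0\Big\}
$$
isomorphically onto the functions in $C^{1,\alpha}(\Sph)$ that are orthogonal to the linear ones.

\section{The smooth correction}\label{sec:correction}

\subsection{Two local problems}

We first treat a single boundary component in a given external field. Let $\mathcal A:=\{1/2\le|x|\le3/2\}$. Below, $\|g\|$ is the norm of $C^5(\mathcal A)$ and $\|h\|$ is the norm of $C^5(\overline B_2)$.

\begin{lem}\label{lem:local}
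There is $\eps_1\in(0,1)$ with the following properties.
\begin{enumerate}[(i)]
\item To each $g$ with $\|g\|\le\eps_1$ one can assign $\phi\in\mathcal X$, $\tau\in\R^n$, and a harmonic function $w$ in $D_\phi$ with $w(0)=0$, such that $U:=-|x|^2/2+w+g$ is constant on $\partial D_\phi$ and
$$
\partial_\nu U(X_\phi(\theta))=1+\tau\cdot\theta.
$$
Here $\nu$ points into $D_\phi$.
\item To each $h$ with $\|h\|\le\eps_1$ one can assign $\phi\in\mathcal X$, $b\in\R^n$, and a harmonic function $z=O(|y|^{1-n})$ in $E_\phi$, such that $U:=\Gamma+z+h+b\cdot y$ is constant on $\partial E_\phi$ and
$$
\partial_\nu U=1\quad\text{on }\partial E_\phi.
$$
Here $\nu$ points into $E_\phi$.
\end{enumerate}
The assignments vanish at zero, commute with $O(n)$, and are Lipschitz. For the last property, $\phi$ is measured in $C^{2,\alpha}(\Sph)$, $w$ in $C^6(\overline B_{1/4})$, and $z$ in $\|\cdot\|_*$. Moreover, $w$ and $z$ are $C^{2,\alpha}$ up to the boundary, $|w|\le C\|g\|$, $|z|\le C\|h\|$, and $|\phi|\le1/10$.
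\end{lem}

\begin{proof}
For $g$ of class $C^5$, the maps $(\phi,g)\mapsto g\circ X_\phi\in C^{2,\alpha}$ and $(\phi,g)\mapsto\nabla g\circ X_\phi\in C^{1,\alpha}$ are of class $C^1$. The normal $\nu\circ X_\phi\in C^{1,\alpha}$ is smooth in $\phi$, and its first variation at $\phi=0$ is tangent to $\Sph$.

For (i), put $w:=I_\phi[\phi+\phi^2/2-g\circ X_\phi]$. Then $U$ is constant on $\partial D_\phi$. The residual
$$
(\phi,\tau,g)\longmapsto\partial_\nu U\circ X_\phi-1-\tau\cdot\theta\ \in C^{1,\alpha}(\Sph)
$$
is $C^1$ and vanishes at the origin. The argument of $I_\phi$ also vanishes there, so the dependence of $I_\phi$ on $\phi$ does not enter the linearization. The derivative in $(\phi,\tau)$ at the origin is therefore
$$
(\dot\phi,\dot\tau)\longmapsto-(\Lambda-1)\dot\phi-\dot\tau\cdot\theta.
$$
This is an isomorphism from $\mathcal X\times\R^n$ onto $C^{1,\alpha}(\Sph)$.

For (ii), put $z:=J_\phi[\Gamma|_{\Sph}-(\Gamma+h+b\cdot y)\circ X_\phi]$, and consider the residual $\partial_\nu U\circ X_\phi-1$. On $\Sph$ we have $\partial_r\Gamma=1$ and $\partial_r^2\Gamma=1-n$. By \eqref{eq:exterior-DN}, the derivative in $(\phi,b)$ at the origin is
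\begin{align*}
(\dot\phi,\dot b)\longmapsto{}&(1-n)\dot\phi+\dot b\cdot\theta+\partial_rJ_0[-\dot\phi-\dot b\cdot\theta]\\
&=(\Lambda-1)\dot\phi-(n-2)\bar{\dot\phi}+n\,\dot b\cdot\theta.
\end{align*}
It multiplies constants by $1-n$ and acts as $\Lambda-1$ on mean-zero elements of $\mathcal X$. Hence it too is an isomorphism.

The implicit function theorem and Lemma~\ref{lem:dirichlet} now give the assignments and their bounds. Local uniqueness gives the equivariance.
\end{proof}

\subsection{The coupled problem}

A \emph{configuration} consists of finitely many centers $x_j\in\R^n$, radii $\rho_j>0$ and slopes $c_j\ge1$, for $1\le j\le m$. Define
$$
q_j:=c_j\rho_j^{n-1},\qquad Q:=\sum_jq_j,\qquad s_j:=1+\sum_{i\ne j}\frac{q_i}{|x_i-x_j|^n}.
$$
Given $0<\eta\le1/16$, we call the configuration \emph{$\eta$-admissible} if, for all $j$ and all $i\ne j$,
\begin{equation}\label{eq:admissible}
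|x_j|\le\frac18,\qquad|x_i-x_j|\ge10\max\{\rho_i,\rho_j\},\qquad Q\le\eta,\qquad\rho_js_j\le\eta.
\end{equation}

Let $H=(g,h_1,\dots,h_m)$ satisfy $\|H\|:=\max\{\|g\|,\|h_1\|,\dots,\|h_m\|\}\le\eps_1$. Lemma~\ref{lem:local} assigns $(\phi_0,\tau,w)$ to $g$ and $(\phi_j,b_j,z_j)$ to $h_j$. Set
$$
D:=D_{\phi_0},\qquad\omega_j:=x_j+\rho_jD_{\phi_j},\qquad\Omega:=D\setminus\bigcup_j\overline\omega_j.
$$
The holes lie in the disjoint balls $B_{2\rho_j}(x_j)\subset B_{1/4}$, so $\Omega$ is a domain of class $C^{2,\alpha}$. Define
\begin{equation}\label{eq:ansatz}
\begin{gathered}
Z_j(x):=c_j\rho_j\,z_j\Big(\frac{x-x_j}{\rho_j}\Big),\qquad V_j(x):=q_j\Gamma(x-x_j)+Z_j(x),\\
u:=-\frac{|x|^2}2+w+\sum_jV_j,\qquad u_j:=u-V_j.
\end{gathered}
\end{equation}
Then $-\Delta u=n$ in $\Omega$, and $-\Delta u_j=n$ throughout $B_{2\rho_j}(x_j)$. We want $g$ and $h_j$ to be the fields that the boundary components actually feel, with the affine part removed in the case of the holes:
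\begin{equation}\label{eq:fixed}
g=\sum_jV_j\quad\text{on }\mathcal A,\qquad
h_j(y)=\frac{u_j(x_j+\rho_jy)-u_j(x_j)-\rho_j\nabla u_j(x_j)\cdot y}{c_j\rho_j}\quad\text{on }\overline B_2.
\end{equation}
The \emph{force} on the $j$-th hole is
\begin{equation}\label{eq:F}
F_j:=\nabla u_j(x_j)-c_jb_j.
\end{equation}

\begin{prop}\label{prop:reduction}
There is $\eta_0=\eta_0(n)>0$ such that, for $\eta\le\eta_0$ and every $\eta$-admissible configuration, \eqref{eq:fixed} has a unique solution with $\|H\|\le\eps_1$. It has the following properties, with constants independent of $m$.
\begin{enumerate}[(i)]
\item One has $\|g\|_{C^6}+\|w\|_{C^6(\overline B_{1/4})}\le CQ$ and $c_j(\|h_j\|_{C^6}+|b_j|)\le C\rho_js_j$. For $0\le k\le6$,
\begin{equation}\label{eq:Z}
|\nabla^kZ_i(x)|\le C\eta\,q_i\rho_i|x-x_i|^{1-n-k}\qquad\text{if }|x-x_i|\ge3\rho_i.
\end{equation}
\item The solution and the forces depend continuously on the configuration. If $R\in O(n)$ permutes the holes' data $(x_j,\rho_j,c_j)$ according to $\pi$, then $\Omega$ and $u$ are $R$-invariant and $F_{\pi(j)}=RF_j$.
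\item If all $F_j$ vanish, then $\tau=0$, and $u$ solves \eqref{eq:serrin} with $c_0=1$ and the given $c_1,\dots,c_m$. The boundary of $\Omega$ is analytic, and
\begin{equation}\label{eq:flux}
c_jP(\omega_j)+n|\omega_j|=\sigma q_j.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\noindent{\bf Step 1: Contraction.}
Let $\mathcal TH=(\tilde g,\tilde h_1,\dots,\tilde h_m)$ be given by the right-hand sides of \eqref{eq:fixed}. Let primes mark the objects associated with a second point $H'$. By Lemma~\ref{lem:local} and scaling, for $|x-x_i|\ge3\rho_i$ and $0\le k\le6$,
\begin{equation}\label{eq:Z-lip}
|\nabla^k(Z_i-Z_i')(x)|\le C\|h_i-h_i'\|\,q_i\rho_i|x-x_i|^{1-n-k}.
\end{equation}
Taking $h_i'=0$ bounds $Z_i$ itself. On $\mathcal A$ we have $|x-x_i|\ge3/8$, and hence
$$
\|\tilde g\|_{C^6}\le CQ,\qquad\|\tilde g-\tilde g'\|\le CQ\|H-H'\|.
$$

Next let $x\in\overline B_{2\rho_j}(x_j)$ and $i\ne j$. Then $|x-x_i|\ge\frac45|x_i-x_j|\ge8\max\{\rho_i,\rho_j\}$. For $2\le k\le6$ this gives
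$$
\rho_j^{k-1}|\nabla^ku_j(x)|\le C\rho_j^{k-1}\Big(1+\sum_{i\ne j}q_i|x_i-x_j|^{2-n-k}\Big)\le C\rho_js_j.
$$
The difference $u_j-u_j'$ is the sum of $w-w'$ and the $Z_i-Z_i'$ with $i\ne j$. It obeys the same bound with the extra factor $\|H-H'\|$. Since $\tilde h_j$ vanishes to second order at the origin,
$$
\|\tilde h_j\|_{C^6}\le Cc_j^{-1}\rho_js_j,\qquad\|\tilde h_j-\tilde h_j'\|\le Cc_j^{-1}\rho_js_j\|H-H'\|.
$$

For small $\eta_0$, the map $\mathcal T$ is thus a contraction of the ball $\|H\|\le\eps_1$ into itself. Its fixed point satisfies (i), by the above bounds and Lemma~\ref{lem:local}. For fixed $H$, the point $\mathcal TH$ is continuous in the configuration, so the fixed point is continuous as well. The map $\mathcal T$ commutes with the symmetries of the configuration, and uniqueness gives the rest of (ii).

\medskip
\noindent{\bf Step 2: The conditions on the holes.}
For $y\in B_2\cap\overline{E_{\phi_j}}$, equations \eqref{eq:ansatz}--\eqref{eq:F} give
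$$
\frac{u(x_j+\rho_jy)}{c_j\rho_j}=\Gamma(y)+z_j(y)+h_j(y)+b_j\cdot y+\frac{F_j\cdot y}{c_j}+\text{constant}.
$$
If $F_j=0$, Lemma~\ref{lem:local}(ii) shows that $u$ is constant and $\partial_\nu u=c_j$ on $\partial\omega_j$.

The flux of $\nabla V_j$ out of $\omega_j$ is $\sigma q_j$, because $\nabla z_j=O(|y|^{-n})$. The flux of $\nabla u_j$ is $-n|\omega_j|$. This proves \eqref{eq:flux}.

\medskip
\noindent{\bf Step 3: The first mode on the outer boundary.}
Near $\partial D$ we have $u=-|x|^2/2+w+g$. So $u$ is constant on $\partial D$, and $\partial_\nu u=1+\tau\cdot\theta$ there, where $\theta=x/|x|$.

Suppose that all $F_j$ vanish. Then the holes contribute nothing to the integral in Lemma~\ref{lem:force}. Taking its scalar product with $\tau$, we obtain
$$
0=\int_{\partial D}\big(2\tau\cdot\theta+(\tau\cdot\theta)^2\big)\,\tau\cdot\nu\,d\mathcal H^{n-1}
=-\frac{2\sigma}n|\tau|^2+O\big((\|\phi_0\|_{C^1}+|\tau|)|\tau|^2\big).
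$$
Since $\|\phi_0\|_{C^1}+|\tau|\le C\eta$, this forces $\tau=0$ when $\eta_0$ is small. Analyticity follows from \cite{KN1977}.
\end{proof}

\section{Extremal domains of arbitrary connectivity}\label{sec:main}

We balance the forces by the Poincar\'e--Miranda theorem. It states that a continuous map from a box in $\R^m$ to $\R^m$ has a zero if, for each $j$, its $j$-th component has opposite signs on the two faces normal to the $j$-th axis.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c_j=1$, so that $q_j=\rho_j^{n-1}$. We shall first choose $A=A(n)\ge10$ and then $\eps_0\le1/2$, both independent of $m$. In Steps 1--3, $m$ is finite.

\medskip
\noindent{\bf Step 1: A box of admissible configurations.}
Let $x_j=t_je_1$ and $d_j:=t_{j+1}-t_j$, where
\begin{equation}\label{eq:box}
|t_1|\le\frac1{16},\qquad A\rho_j\le d_j\le4q_j^{1/n}\quad(1\le j<m).
\end{equation}
For small $\eps_0$ these intervals are nondegenerate and $\sum_jd_j\le1/16$. If $i<j$, then $|x_i-x_j|\ge d_i\ge A\rho_i$. Thus
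\begin{equation}\label{eq:separation}
|x_i-x_j|\ge A\max\{\rho_i,\rho_j\}\qquad(i\ne j).
\end{equation}
By \eqref{eq:lacunary}, we have $Q\le2\eps_0$ and
$$
\rho_js_j\le\rho_j+\sum_{i<j}\frac{\rho_j}{\rho_i}+\sum_{i>j}\Big(\frac{\rho_i}{\rho_j}\Big)^{n-1}\le5\eps_0.
$$
Hence Proposition~\ref{prop:reduction} applies on the whole box, with $\eta=5\eps_0$. Every orthogonal map fixing $e_1$ is a symmetry of the configuration, so $F_j=f_je_1$ for continuous real functions $f_j$.

\medskip
\noindent{\bf Step 2: The relative force across a gap.}
Fix $j<m$ and set
$$
M_j:=q_jd_j^{1-n},\qquad k_j(t):=1+\sum_{i\ne j,j+1}\frac{q_i}{|t-t_i|^n},\qquad N_j:=\int_{t_j}^{t_{j+1}}k_j\,dt.
$$
We claim that
\begin{equation}\label{eq:gap}
\frac12M_j-(n+1)N_j\le f_{j+1}-f_j\le3M_j-\frac14N_j.
\end{equation}
With $U:=u-V_j-V_{j+1}$, the definition \eqref{eq:F} gives
\begin{equation}\label{eq:three-terms}
f_{j+1}-f_j=\int_{t_j}^{t_{j+1}}\partial_1^2U(te_1)\,dt+\big[\partial_1V_j(x_{j+1})-\partial_1V_{j+1}(x_j)\big]-(b_{j+1}-b_j)\cdot e_1.
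\end{equation}

On the axis, $\partial_1^2\Gamma(te_1)=-(n-1)|t|^{-n}$. For $t\in[t_j,t_{j+1}]$ and $i\ne j,j+1$, we have $|t-t_i|\ge A\rho_i$. Proposition~\ref{prop:reduction}(i) then gives $|\partial_1^2w|\le C\eps_0$ and $|\partial_1^2Z_i|\le C\eps_0q_i|t-t_i|^{-n}$. For small $\eps_0$ it follows that
$$
\frac12k_j(t)\le-\partial_1^2U(te_1)\le n\,k_j(t).
$$
By \eqref{eq:Z} and \eqref{eq:lacunary}, the bracket in \eqref{eq:three-terms} equals $(1+O(\eps_0))M_j$. It therefore lies between $\frac34M_j$ and $2M_j$.

It remains to estimate $b_\ell$ for $\ell\in\{j,j+1\}$. The interval $[t_j,t_{j+1}]$ contains an interval of length $A\rho_\ell$ with endpoint $t_\ell$. On that interval, \eqref{eq:separation} gives $|t-t_i|\le2|t_\ell-t_i|$ for $i\ne\ell$, and hence $k_j(t)\ge2^{-n}k_j(t_\ell)$. Consequently,
$$
\rho_\ell s_\ell\le\rho_\ell k_j(t_\ell)+\rho_\ell q_jd_j^{-n}\le\frac{2^nN_j+M_j}A.
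$$
Since $|b_\ell|\le C\rho_\ell s_\ell$, we can fix $A=A(n)$ so large that $|b_j|+|b_{j+1}|\le\frac14(M_j+N_j)$. This proves \eqref{eq:gap}.

\medskip
\noindent{\bf Step 3: Signs on the faces.}
If $d_j=4q_j^{1/n}$, then $M_j=4^{-n}d_j\le d_j/16$, while $N_j\ge d_j$. So $f_{j+1}-f_j<0$ by \eqref{eq:gap}.

If $d_j=A\rho_j$, then $M_j=A^{1-n}$, while
$$
N_j\le A\rho_j+A\rho_j\sum_{i<j}\frac{q_i}{(A\rho_i)^n}+\sum_{i\ge j+2}q_i\int_{A\rho_{j+1}}^\infty\frac{dr}{r^n}\le(A+4)\eps_0.
$$
So $f_{j+1}-f_j>0$ once $\eps_0$ is small.

Finally, Proposition~\ref{prop:reduction}(i) and \eqref{eq:separation} give
$$
|f_1+t_1|\le C\Big(Q+\rho_1s_1+\sum_{i>1}q_i\rho_1^{1-n}\Big)\le C\eps_0.
$$
Hence $f_1$ has opposite signs on the faces $t_1=\pm1/16$.

The Poincar\'e--Miranda theorem gives a point of \eqref{eq:box} at which $f_1$ and all the differences $f_{j+1}-f_j$ vanish. There all the forces vanish. Proposition~\ref{prop:reduction}(iii) and Lemma~\ref{lem:extremal} prove the theorem for finite $m$.

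\medskip
\noindent{\bf Step 4: Infinitely many holes.}
Now let the sequence be infinite. For each finite $m$, apply the preceding steps to $\rho_1,\dots,\rho_m$. The resulting functions $g$ and $h_j$ are bounded in $C^6$, uniformly in $m$. Along a diagonal subsequence, each $x_j$ converges, and $g$ and each $h_j$ converge in $C^5$. By Lemma~\ref{lem:local}, the objects $\phi_0,\tau,w,\phi_j,b_j,z_j$ converge as well. We keep the same notation for the limits. They satisfy \eqref{eq:Z}, \eqref{eq:box} and \eqref{eq:separation}.

For fixed $j$ and $N\ge j$, the sum of the $C^5$ norms of the $V_i$ with $i>N$, taken on $\mathcal A$ and on $\overline B_{2\rho_j}(x_j)$, is at most $C(n,\rho_j)\sum_{i>N}q_i$. This bound is uniform in $m$. Therefore \eqref{eq:fixed}, $F_j=0$ and $\tau=0$ pass to the limit, with $u$ now given by the infinite series in \eqref{eq:ansatz}.

As in the proof of Proposition~\ref{prop:reduction}, we get $\nabla u=\nu$ on $\partial D$ and on each $\partial\omega_j$, together with \eqref{eq:size}. These hypersurfaces are analytic, and $u$ continues across each of them.

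The holes converge to the point $x_\infty:=\lim x_j$, which lies in no $\overline\omega_j$. Put
$$
\Omega:=D\setminus\Big(\{x_\infty\}\cup\bigcup_j\overline\omega_j\Big),\qquad\Omega^N:=D\setminus\bigcup_{j\le N}\overline\omega_j.
$$
Then $\Omega$ is a domain with $\overline\Omega=\overline D\setminus\bigcup_j\omega_j$. Moreover, $|\Omega^N|\to|\Omega|$ and $P(\Omega^N)\to P(\Omega)$, and this limit is finite by \eqref{eq:size}.

\medskip
\noindent{\bf Step 5: Extremality of the limit.}
The function $u^N:=-|x|^2/2+w+\sum_{i\le N}V_i$ differs from $u$ by a function that is harmonic near $\partial\Omega^N$. It therefore extends to a solution of $-\Delta u^N=n$ near $\overline{\Omega^N}$. For $i>N$, the point $x_i$ has distance at least $8\rho_N$ from $\partial\Omega^N$. Hence, on $\partial\Omega^N$,
$$
|\nabla u^N-\nu|\le\sum_{i>N}|\nabla V_i|\le C\Big(\frac{\rho_{N+1}}{\rho_N}\Big)^{n-1}=:e_N,
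$$
and $e_N\to0$. Lemma~\ref{lem:extremal}(ii) gives $\lambda(\overline\Omega)\le\lambda(\overline{\Omega^N})\le1+e_N$. In the limit it gives $\lambda(\overline\Omega)\le1$ and $n|\Omega|=P(\Omega)$.

Conversely, let $f$ be a harmonic vector field near $\overline\Omega$. Its domain contains a neighborhood of $x_\infty$, so it contains $\overline{\Omega^N}$ for large $N$. Since $\partial\Omega^N\subset\overline\Omega$, Lemma~\ref{lem:extremal}(i) yields
$$
\sup_{\overline\Omega}|x-f|\ge\frac{n|\Omega^N|}{P(\Omega^N)}\longrightarrow1.
$$
Thus $\lambda(\overline\Omega)=1$.
\end{proof}

\section{Domains generated by central configurations}\label{sec:central}

Fix $\xi^0$ and $\mu$ as in Theorem~\ref{thm:central}. In this section constants may also depend on them. Define
$$
F^0_j(\xi):=-\xi_j+\sum_{i\ne j}\mu_i\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|^n}=-\frac1{\mu_j}\nabla_{\xi_j}W(\xi).
$$
The field $F^0$ is tangent to $\mathcal L$. Its restriction to $\mathcal L$ is the gradient of $-W|_{\mathcal L}$ for the scalar product $\sum_j\mu_j\,\xi_j\cdot\xi_j'$. Hence $\xi^0$ is a nondegenerate zero of $F^0|_{\mathcal L}$. Choose a closed ball $\mathcal B\subset\mathcal L$ centered at $\xi^0$ which contains no collision and no other zero. Then $F^0$ has Brouwer degree $\pm1$ on $\mathcal B$.

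For $\xi\in\mathcal B$ we take
\begin{equation}\label{eq:scaling}
x_j=\delta\xi_j,\qquad q_j=\delta^n\mu_j.
\end{equation}
We shall choose radii $\rho_j=o(\delta)$ that are invariant under the permutations $\pi_R$ and satisfy $c_j:=q_j\rho_j^{1-n}\ge1$. Then $s_j=O(1)$, and the configuration is $\eta_0$-admissible for small $\delta$. By Proposition~\ref{prop:reduction}, the force $F=(F_1,\dots,F_m)$ belongs to $\mathcal L$, and
$$
|F_j-\delta F_j^0(\xi)|\le|\nabla w(x_j)|+\sum_{i\ne j}|\nabla Z_i(x_j)|+c_j|b_j|\le C\big(\delta^n+\max_i\rho_i\big).
$$
Consequently,
\begin{equation}\label{eq:force-limit}
\delta^{-1}F\longrightarrow F^0\qquad\text{uniformly on }\mathcal B\text{ as }\delta\to0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
Take $\rho_j=q_j^{1/(n-1)}$, so that $c_j=1$ and $\rho_j=O(\delta^{n/(n-1)})=o(\delta)$. By \eqref{eq:force-limit} and the stability of the degree, $F$ has a zero in $\mathcal B$ for every small $\delta$. These zeros tend to $\xi^0$, since it is the only zero of $F^0$ in $\mathcal B$.

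Proposition~\ref{prop:reduction} and Lemma~\ref{lem:extremal} give a $G$-invariant extremal domain with analytic boundary. The asymptotic description follows from $\|\phi_0\|_{C^{2,\alpha}}\le C\delta^n$ and $\|\phi_j\|_{C^{2,\alpha}}\le C\rho_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
We now treat the radii as further unknowns. Let $\mathcal L'\subset\R^m$ be the subspace fixed by all the permutations $\pi_R$. For $\gamma\in\mathcal L'\cap[1/4,3/4]^m$, define $\rho_j$ by $q_j\Gamma(\rho_je_1)=-\gamma_j$. That is,
$$
\rho_j=e^{-\gamma_j/q_j}\quad(n=2),\qquad\rho_j=\Big(\frac{q_j}{(n-2)\gamma_j}\Big)^{1/(n-2)}\quad(n\ge3).
$$
Uniformly in $\gamma$, we have $\rho_j=o(\delta)$ and $c_j=q_j\rho_j^{1-n}\to\infty$. So \eqref{eq:force-limit} holds uniformly in $(\xi,\gamma)$. Set
$$
Y_j:=\frac1\sigma\int_{\Sph}u\big(x_j+\rho_jX_{\phi_j}(\theta)\big)\,d\mathcal H^{n-1}(\theta)-u|_{\partial D}.
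$$
By Proposition~\ref{prop:reduction}(ii), $Y$ is a continuous function of $(\xi,\gamma)$ with values in $\mathcal L'$.

On $\partial D$, the bounds $|\phi_0|+|w|+|g|\le CQ$ give $u=-\frac12+O(\delta^n)$. At a point $x_j+\rho_jy$ of $\partial\omega_j$,
$$
V_j=-\gamma_j+c_j\rho_j\big(\Gamma(y)-\Gamma(e_1)+z_j(y)\big)=-\gamma_j+O(c_j\rho_j\|h_j\|)=-\gamma_j+O(\rho_j^2).
$$
At the same point $u_j=O(\delta^2|\log\delta|)$, by \eqref{eq:scaling} and \eqref{eq:Z}. Therefore
$$
(\delta^{-1}F,\,Y)\longrightarrow\Big(F^0(\xi),\ \big(\tfrac12-\gamma_j\big)_{j=1}^m\Big)
$$
uniformly on $\mathcal B\times(\mathcal L'\cap[1/4,3/4]^m)$. The limit map has a single zero, which is interior and nondegenerate. Hence $(F,Y)$ has a zero for every small $\delta$, and at these zeros $\xi\to\xi^0$.

At such a zero, $u$ solves \eqref{eq:serrin} by Proposition~\ref{prop:reduction}(iii), and $Y=0$ says that $a_j=a_0$ for all $j$. The function $u-a_0$ has the required properties.
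\end{proof}

\end{document}
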